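\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\su}{\mathcal{SU}_C(2)}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

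\begin{document}

\begin{center}
{\LARGE On the stable birational type of moduli spaces of vector bundles}\\[4pt]
{\small An incompressibility theorem for $\su$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $\su$ be the moduli space of semistable rank 2 bundles with trivial determinant on a very general complex curve of genus $g\ge16$. We show that $\su$ is not stably birational to any variety of smaller dimension. In particular it is not ruled, and the King--Schofield reduction cannot be improved when rank and degree have greatest common divisor 2. We also show that the stable birational type of $\su$ depends on at least $2g-2$ of the moduli of $C$. Both results come from a rigidity property of the generic point of $\su$, which we prove by reducing bundles of quaternionic modules modulo 2.
\end{abstract}

\section{Introduction}

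The birational geometry of moduli of bundles on curves has been studied since these spaces were constructed. Narasimhan and Ramanan \cite{NR} found that $\su\cong\PP^3$ in genus 2, and Newstead \cite{Ne} proved rationality in rank 2 and odd degree. King and Schofield \cite{KS} then showed that the moduli space $\mathcal{SU}_C(r,d)$ of bundles of rank $r$ with fixed determinant of degree $d$ is birational to the product of $\mathcal{SU}_C(h,0)$ with an affine space, where $h=\gcd(r,d)$. So $\su$ is the first space left over by their reduction.

Several facts place $\su$ close to the rational varieties. It is dominated by a projective space of extensions with rational curves as fibers, and its desingularization has trivial Brauer group \cite{Ni}. Alzati and Bolognesi \cite{AB} constructed a fibration $\su\dashrightarrow\PP^g$ whose general fiber is birational to $\cM_{0,2g}$. The generic fiber is however a twisted form of this rational variety, and such forms can be irrational \cite{FR,HTZ}. One is led to ask how many of the $3g-3$ parameters of $\su$ can be split off as an affine space. We prove that in large genus none of them can, even after adding variables.

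\begin{theorem}\label{main}
Let $C$ be a very general complex curve of genus $g\ge16$, or the curve $y^2+y=x^{255}$. If the identity of $\su$ factors rationally through $Y\times\Aff^b$, then $\dim Y\ge3g-3$. In particular $\su$ is not stably birational to any variety of smaller dimension, and it is not ruled.
\end{theorem}

Here the identity of $V$ \emph{factors rationally} through $V'$ if there are dense open sets $U\subset V$, $W\subset V'$ and morphisms $U\to W\to U$ composing to the identity. When $Y$ is a point, the theorem says that $\su$ is not retract rational. \emph{Very general} means that $C$ lies on no proper subvariety of $\cM_g$ defined over $\QQ$. The proof also gives curves over number fields in each genus $g\geq16$.

It follows that the stable birational type of $\su$ determines the genus of a very general curve, if that genus is at least 16. It also remembers about two thirds of the moduli of the curve.

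\begin{theorem}\label{moduli}
Let $C$ be a very general curve of genus $g\ge16$. Let $T\subset\cM_g$ be an irreducible locally closed subvariety through $C$ along which the stable birational type of $\su$ is constant. Then:
\begin{enumerate}
\item[(i)] the closure of $T$ in $\overline{\cM}_g$ consists of curves of compact type;
\item[(ii)] $T$ has codimension at least $2g-2$.
\end{enumerate}
\end{theorem}

Combining Theorem \ref{main} with \cite{KS} and \cite{AB} gives the following.

\begin{corollary}
Let $C$ be very general of genus $g\ge16$. If $\gcd(r,d)=2$, the least dimension of a variety stably birational to $\mathcal{SU}_C(r,d)$ is exactly $3g-3$. The generic fiber of $\su\dashrightarrow\PP^g$ is not stably birational over $\CC(\PP^g)$ to any variety of dimension less than $2g-3$.
\end{corollary}

Our results say nothing about arbitrary curves, nor about $g<16$. We also do not prove that $T$ is a point.

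The idea of the proof is the following. A point of $\su$ over a field $F$ is a bundle of rank one modules over a quaternion algebra. If $F$ is $2$-adic with imperfect residue field $\kappa$, this algebra can reduce to a \emph{commutative} inseparable extension $B/\kappa$, and the bundle reduces to a line bundle over $B$. Fixing the determinant imposes additive equations on the coordinates of this line bundle. When the Jacobian has 2-rank zero and enough small Newton slopes, in the precise sense used below, these equations define a variety of dimension $3g-3$ which is not separably uniruled.

The use of reductions which are not separably uniruled is due to Koll\'ar \cite{Ko1}, and Totaro \cite{To} applied Koll\'ar's differential forms to stable rationality. We use a tensor product of forms in place of a form, together with the specialization of $R$-equivalence of Koll\'ar and Madore (see \cite{Ko2}). The link between wildly ramified algebras and logarithmic forms goes back to Kato \cite{Ka}. Our additive equations define unipotent groups of the kind studied by Oesterl\'e \cite{Oe}.

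\medskip
\textbf{Description of contents.} Section 2 introduces the rigidity property and a criterion for it by specialization. Section 3 is the core of the paper: it constructs the variety in characteristic 2 and shows that it is not separably uniruled. In Section 4 we realize this variety in the reduction of $\su$ and prove Theorem \ref{main}. Section 5 contains the proof of Theorem \ref{moduli}.

\section{Rigidity of the generic point}

Let $V$ be a variety over an algebraically closed field $k_0$. A point of $V$ with values in a field $F\supset k_0$ is \emph{generic} if its image is the generic point of $V$. We write $\delta$ for the tautological point with values in $k_0(V)$. Recall that two $F$-points of a projective variety are \emph{$R$-equivalent} if they are joined by a chain of maps from $\PP^1_F$, linked at $F$-points of $\PP^1$.

We call $V$ \emph{rigid} if, for every projective model $\overline V$ and every field $F=k_0(V)(z_1,\dots,z_a)$, all points of $\overline V(F)$ which are $R$-equivalent to $\delta$ are generic.

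\begin{lemma}\label{dim}
If $V$ is rigid and its identity factors rationally through $Y\times\Aff^b$, then $\dim Y\ge\dim V$.
\end{lemma}

\begin{proof}
Let $U\to W\xrightarrow{r}U$ be the factorization and $(y,z)\in W$ the image of $\delta$. Choose $z_0\in\Aff^b(k_0)$ with $(y,z_0)\in W$. The line through $z$ and $z_0$ shows that $r(y,z_0)$ is $R$-equivalent to $\delta$, so it is generic. But it is defined over $k_0(y)$.
\end{proof}

Let now $K$ be a complete discretely valued field with valuation ring $O$, uniformizer $\varpi$ and algebraically closed residue field $k$. Let $F\supset K$ be a complete discretely valued field with the same uniformizer and with residue field $\kappa$. Then $K$ is algebraically closed in $F$. Replacing $K$ by a finite extension $K'$, and $F$ by $FK'$, preserves this situation and does not change $\kappa$.

\begin{lemma}\label{spec}
Let $\cZ$ be projective over $O$. Points of $\cZ(F)$ which are $R$-equivalent have $R$-equivalent reductions in $\cZ(\kappa)$.
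\end{lemma}

\begin{proof}
Write a map $\PP^1_F\to\cZ\subset\PP^s$ as $u\mapsto[\sum_{j=0}^e c_ju^j]$, with $c_j\in F^{s+1}$ and $c_0,c_e\neq0$. After extending $K$, the Newton polygon of the $c_j$ has integral slopes. For an edge with end points $j$ and $j'$, rescale $u$ and the polynomial by powers of $\varpi$ and reduce. This gives a map $\PP^1_\kappa\to\cZ$ joining the reductions of $[c_j]$ and $[c_{j'}]$.
\end{proof}

For a finitely generated extension $\kappa/k$ consider the following property.
\begin{quote}
(N) Every separable $k$-embedding $\kappa\to L(u)$, with $L/k$ finitely generated and $u$ a variable, has image in $L$.
\end{quote}
Recall that an embedding is separable if and only if it preserves linear independence of differentials over $k$.

\begin{proposition}\label{criterion}
Let $M$ be a geometrically integral $K$-variety of dimension $d$, and let $m\in M(F)$. Suppose that the subfield $K(m)\subset F$ has residue field $\kappa$, and that $\kappa$ is finitely generated of transcendence degree $d$ and satisfies \textup{(N)}. Then $M_{\overline K}$ is rigid.
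\end{proposition}

\begin{proof}
The residual transcendence degree is at most the transcendence degree, so $m$ is generic and we may identify it with $\delta$. Choose $h_1,\dots,h_s\in K(M)$ whose residues generate $\kappa$. Let $\cZ\subset\PP^s_O$ be the closure of the image of $h=(1:h_1:\dots:h_s)$. The special fiber $\cZ_k$ has dimension at most $d$. So the reduction $\xi$ of $h(m)$ is a generic point of $\cZ_k$, with residue field $\kappa$.

A chain as in the definition of rigidity is defined over $K'(M)(z_1,\dots,z_a)$ with $K'/K$ finite. Embed this field in the completion of $FK'(z_1,\dots,z_a)$ for the Gauss valuation. The residue field becomes $L=\kappa(z_1,\dots,z_a)$.

A map $\PP^1_L\to\cZ_k$ sending $0$ to $\xi\in\cZ(L)$ gives an embedding $\kappa\to L[u]_{(u)}$ which reduces to the inclusion at $u=0$. It is therefore separable, and by (N) the map is constant. So $\xi$ is alone in its $R$-equivalence class.

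Suppose that a link of the chain starts at a generic point whose image under $h$ reduces to $\xi$. The link lifts to the closure of the graph of $h$. By Lemma \ref{spec}, the image of its other end also reduces to $\xi$, and so that end is generic too. We conclude by induction along the chain.
\end{proof}

\section{A variety in characteristic two}

In this section $k$ is algebraically closed of characteristic 2, and $\Omega_E$ denotes differentials over $k$.

\subsection{Types and their fields}

A \emph{type} consists of a set of $g$ indices, a permutation $j\mapsto j'$, powers of two $N_j\ge2$, and numbers $0<\rho_j<1$ such that
\begin{equation}\label{type}
N_j\rho_{j'}=1+\rho_j .
\end{equation}
Each cycle of the permutation contains an index with $N_j\ge4$, because $N_j=2$ forces $\rho_{j'}>\rho_j$. We will use the following observation, valid on any union of cycles:
\begin{equation}\label{max}
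N_jr_{j'}\le m+r_j\ \text{ for all } j\quad\Longrightarrow\quad r_j\le\rho_jm\ \text{ for all } j.
\end{equation}
To see it, choose $j'$ so that $r_{j'}-\rho_{j'}m$ is maximal.

Put $w_j=3/4$ if $j'=j$ and $N_j=16$, and $w_j=\min(3/4,\,1-4\rho_j)$ otherwise. In both cases $w_j<1-3\rho_j$. The type is \emph{admissible} if there is a union of cycles $I$ such that
\[
\rho_i<1/3\ \text{ for } i\in I,\qquad \sum_{i\in I}w_i\ge3 .
\]
Fix such a type. Put $\nu=|I|\ge4$, and number the indices so that $1,2\in I$.

We consider extensions $B=\kappa(\zeta_1,\zeta_2)$ of degree 4 with $\zeta_1^2=t_1$ and $\zeta_2^2=t_2$ in $\kappa$, together with elements
\[
\zeta_j=a_j+b_j\zeta_1+c_j\zeta_2+d_j\zeta_1\zeta_2\qquad(3\le j\le g)
\]
and a $\kappa$-linear form $\tau:B\to\kappa$ such that
\begin{equation}\label{system}
\tau(1)=1,\qquad \tau(\zeta_j)=\zeta_{j'}^{N_j}\quad(1\le j\le g).
\end{equation}
The form $\tau$ is determined by $s=\tau(\zeta_1\zeta_2)$ and the equations for $j=1,2$. The other $g-2$ equations are polynomial in $t_1,t_2,s,a_j,b_j,c_j,d_j$. Their Jacobian with respect to the $a_j$ is the identity. So they define a scheme, nonempty since it contains the origin, which is \'etale over the space $\Aff^{3g-3}$ with coordinates $t_1,t_2,s,b_j,c_j,d_j$. From now on $\kappa$ is the function field of one of its components.

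\begin{theorem}\label{core}
For an admissible type, the field $\kappa$ satisfies \textup{(N)}.
\end{theorem}

Let $\kappa_I\subset\kappa$ be generated by $t_1,t_2,s$ and the coefficients of the $\zeta_i$ with $i\in I$. It has transcendence degree $3\nu-3$, and $\kappa/\kappa_I$ is separable. The strategy is to attach to $\kappa_I$ a tensor which is regular along every divisor. This makes $\kappa_I$ constant on separable families of rational curves. The remaining coordinates are then treated directly.

\subsection{A canonical tensor}

Let $E$ be a finitely generated separable extension of $\kappa_I$. We write again $B$ for $E(\zeta_1,\zeta_2)$ and extend $\tau$ linearly. By \emph{coordinates} we mean a pair $x,y$ generating $B$ over $E$. Put $X=x^2$ and $Y=y^2$, and let $T(f)$ be the coefficient of $xy$ of $f\in B$ in the basis $1,x,y,xy$.

Let $\tilde x,\tilde y$ be other coordinates, with $d\tilde x\wedge d\tilde y=J\,dx\wedge dy$ in $\Omega^2_{B/E}$. Then $d\tilde X\wedge d\tilde Y=J^2dX\wedge dY$ in $\Omega^2_E$. So $f\,dx\wedge dy\mapsto f^2dX\wedge dY$ is independent of coordinates. The Cartier operator sends the latter form to $T(f)\,dX\wedge dY$. Hence
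\begin{equation}\label{change}
\tilde T(f)=J^{-2}\,T(Jf).
\end{equation}

Put $x_0=\zeta_1+\tau(\zeta_1)$, $w=\zeta_2+\tau(\zeta_2)$ and $y_0=x_0w+\tau(x_0w)$. These are coordinates, and $\tau$ vanishes on $x_0$, $y_0$ and $x_0y_0$. Set $\mu=d\log x_0\wedge d\log y_0\in\Omega^2_{B/E}$. In arbitrary coordinates write
\[
\mu=\lambda\,dx\wedge dy,\qquad \sigma=\lambda^2\,dX\wedge dY\in\Omega^2_E .
\]
The identity $T(\lambda f)=\lambda^2\tau(f)$ is clear in the coordinates $x_0,y_0$, so by \eqref{change} it always holds. In particular
\begin{equation}\label{T}
T(\lambda)=\lambda^2,\qquad T(\lambda\zeta_i)=\lambda^2\zeta_{i'}^{N_i}\quad(i\in I).
\end{equation}

Let $\cD$ be the $E$-space of $k$-derivations of $B$ which preserve $E$. Let $\cF$ be the space of derivations of $E$ which kill $t_1$ and $t_2$, or equivalently all squares of elements of $B$. There is an exact sequence
\[
0\to\Der(B/E)\to\cD\to\cF\to0,
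\]
which we split by extending $D\in\cF$ so that $Dx=Dy=0$. Let $Z\subset\Omega^2_{B/E}$ be the space of exact forms. It is the kernel of $T$, with basis $(1,x,y)\,dx\wedge dy$. Put $\zeta_0=1$. Lie derivative gives an $E$-linear map
\[
\Phi:\cD\to Z^{\nu+1},\qquad D\mapsto\bigl(\mathrm{Lie}_D(\zeta_i\mu)\bigr)_{i\in\{0\}\cup I}.
\]
The values are exact for $D\in\Der(B/E)$ by Cartan's formula. They are exact for $D\in\cF$ because $D$ commutes with $T$ and kills the right hand sides of \eqref{T}.

We have $\Phi(D)=0$ if and only if $D$ kills $\mu$ and all the $\zeta_i$. In the coordinates $\zeta_1,\zeta_2$, the coefficients of $\lambda$ are $\lambda^2s$, $\lambda^2\tau(\zeta_2)$, $\lambda^2\tau(\zeta_1)$ and $\lambda^2$. So $\ker\Phi$ consists of the derivations which kill $\zeta_1$, $\zeta_2$ and $\kappa_I$. By separability it has codimension $8+(3\nu-5)=3(\nu+1)$. Thus $\Phi$ is surjective, and it is injective on $\Der(B/E)$.

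Let $\xi_1,\dots,\xi_8$ be the basis $e\partial_x,e\partial_y$ of $\Der(B/E)$, where $e\in\{1,x,y,xy\}$. Using the above basis of $Z$, define an alternating form on $\cF$ by
\[
\vartheta(D_1,\dots,D_{3\nu-5})=\det(\Phi\xi_1,\dots,\Phi\xi_8,\Phi D_1,\dots,\Phi D_{3\nu-5}).
\]
It does not depend on how the $D_l$ are extended to $B$. By the description of $\ker\Phi$, the form $dX\wedge dY\wedge\vartheta\in\Omega_E^{3\nu-3}$ is a nonzero multiple of a volume form of $\kappa_I$.

\begin{lemma}\label{invariant}
The tensor
\[
\Theta=\lambda^{-2(\nu+3)}\,(dX\wedge dY\wedge\vartheta)\otimes(dX\wedge dY)^{\otimes(\nu-2)}
\]
is independent of the coordinates.
\end{lemma}

\begin{proof}
Let $\Delta$ be the determinant of $(1,\tilde x,\tilde y,\tilde x\tilde y)$ in the basis $(1,x,y,xy)$. In any coordinates the pairing $T(ff')$ has Gram determinant 1, and the norm of $J$ is $J^4$. So \eqref{change} gives $1=\Delta^2J^4J^{-8}$, that is $\Delta=J^2$.

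The basis of $\Der(B/E)$ therefore changes with determinant $\Delta^2J^{-4}=1$. The basis of $\Omega^2_{B/E}$ changes with determinant $\Delta J^4=J^6$. The generator of $\Omega^2_{B/E}/Z$ changes by $J^2$, so the basis of $Z$ changes by $J^4$. Hence $\tilde\vartheta=J^{-4(\nu+1)}\vartheta$. Since $\tilde\lambda=\lambda/J$, the total exponent of $J$ in $\Theta$ is $2(\nu+3)+2(\nu-1)-4(\nu+1)=0$.
\end{proof}

\subsection{Regularity of the tensor}

\begin{proposition}\label{regular}
The tensor $\Theta$ is regular on every smooth model of $E$.
\end{proposition}

\begin{proof}
Let $R$ be the local ring of a prime divisor, with uniformizer $\pi$. Extend its valuation $v$ to $B$, with $v(\pi)=1$. Since $R$ is excellent and $B^2\subset E$, the ramification index and residue degree of $B/E$ are either $(1,4)$ or $(2,2)$.

In the first case take as coordinates two units generating the residue extension. Then $dX,dY,d\pi$ are part of a basis of $\Omega_R$. In the second case take a uniformizer $x$ and a unit $y$ generating the residue extension, and put $\pi=X$. Then $dX,dY$ are part of a basis of $\Omega_R$. In both cases the valuation of an $E$-linear combination of $1,x,y,xy$ is the least valuation of its terms. Moreover
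\[
\ord\Theta=\min v\bigl(\vartheta(D_1,\dots,D_{3\nu-5})\bigr)-2(\nu+3)v(\lambda),
\]
where the $D_l$ run through a basis of the module of elements of $\cF$ preserving $R$. The entries of our determinant are the coefficients of $\partial_x(e\lambda\zeta_i)$, $\partial_y(e\lambda\zeta_i)$ and $D_l(\lambda\zeta_i)$.

\medskip
\textbf{Step 1: ramification index 1.} Put $m=v(\lambda)$ and $r_i=\max(0,-v(\zeta_i))$. We have $v(T(f))\ge v(f)$, so \eqref{T} gives $m\ge0$ and $N_ir_{i'}\le m+r_i$. By \eqref{max}, $r_i\le\rho_im$. If $m=0$, all entries are integral and we are done.

Let $m>0$. We may suppose that at most one of the $D_l$ does not kill $\pi$. The three rows of index $i$ have entries of valuation at least $m-r_i$, except in that one column, where 1 may be lost. Therefore
\[
\ord\Theta\ \ge\ (\nu-3)m-3\sum_{i\in I}r_i-1\ \ge\ m\Bigl(\sum_{i\in I}(1-3\rho_i)-3\Bigr)-1\ >\ -1 .
\]

\textbf{Step 2: ramification index 2, the basic estimates.} Put
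\[
n=2v(\lambda),\qquad m=n+1,\qquad r_i=\max(0,-2v(\zeta_i)),\qquad n_i=n-r_i,
\]
and let $\epsilon_i\in\{0,1\}$ be the parity of $n_i$. Now $v(T(f))\ge\lfloor v(f)\rfloor$. The first equation in \eqref{T} gives $n\ge\lfloor n/2\rfloor$, so $m\ge0$. The second gives
\begin{equation}\label{pole}
N_ir_{i'}\le n+\epsilon_i+r_i\qquad\text{whenever } r_{i'}>0 .
\end{equation}
By \eqref{max} we again have $r_i\le\rho_im$.

Let $\Lambda_i$ be the lattice of elements of $E+Ex+Ey$ of valuation at least $n_i/2$. Its determinant has valuation $2\lceil n_i/2\rceil+\lfloor n_i/2\rfloor=\lceil3n_i/2\rceil$. The $D_l$ kill $\pi$, so they do not lower valuations. Neither does $\partial_y$, while $\partial_x$ lowers them by at most $1/2$. So all columns lie in $\Lambda=\bigoplus\Lambda_i$, except those of $\partial_x$ and $y\partial_x$, which lie in $\pi^{-1}\Lambda$. This gives
\begin{equation}\label{bound}
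\ord\Theta\ \ge\ \lceil3n/2\rceil-3n-2+\frac12\sum_{i\in I}q_i,\qquad q_i=n+\epsilon_i-3r_i .
\end{equation}
If all the $n_i$, including $n_0=n$, are even, then these two columns lie in $\Lambda$ too, and the term $-2$ can be dropped.

\medskip
\textbf{Step 3: conclusion.} Suppose first that all $r_i$ vanish. If $n$ is odd, the bound \eqref{bound} is $(\nu-3)m/2\ge0$. If $n$ is even, the improved bound is $(\nu-3)n/2\ge0$.

Suppose that some $r_i$ is positive. Since $\rho_i<1/3$, we have $m\ge4$. We claim that $q_i\ge w_im$ for every $i\in I$.
\begin{itemize}
\item If $r_i=0$, then $q_i\ge m-1\ge3m/4$.
\item If $r_i\ge1$, then $q_i\ge m-4r_i\ge(1-4\rho_i)m$.
\item If $r_i\ge1$, $i'=i$ and $N_i=16$, then \eqref{pole} reads $15r_i\le n+\epsilon_i$. So $q_i\ge\frac45(n+\epsilon_i)$. This is at least $3m/4$, because $n+\epsilon_i\ge15$ and $m\le n+\epsilon_i+1$.
\end{itemize}
Hence $\sum q_i\ge3m$, and \eqref{bound} gives $\ord\Theta\ge-3n/2-2+3m/2=-1/2$. As the order is an integer, it is nonnegative.
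\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Let $\kappa\subset E=L(u)$ be separable. On $\PP^1_L$ the sheaf of differentials over $k$ is $(\Omega_L\otimes\cO)\oplus\cO(-2)$. So the regular tensor $\Theta$ does not involve $du$. Its first factor is a nonzero multiple of a volume form of $\kappa_I$, hence $\partial/\partial u$ kills $\kappa_I$. This means $\kappa_I\subset L(u^2)$. This embedding is again separable, and repeating the argument gives $\kappa_I\subset\bigcap_lL(u^{2^l})=L$.

Put $B_L=L(\zeta_1,\zeta_2)$. Then $B=B_L(u)$ and $\tau(B_L)\subset L$. Let $R$ be the local ring of a closed point of $\PP^1_L$, with valuation $v$. Its integral closure in $B$ is $R\otimes_LB_L$, which $\tau$ maps into $R$. For all indices $j$ put $p_j=\max(0,-v(\zeta_j))\in\frac12\ZZ$. By \eqref{system},
\[
N_jp_{j'}\le\lceil p_j\rceil .
\]
The largest value $p$ of the $p_j$ satisfies $2p\le\lceil p\rceil$, so $p\le1/2$. Then $p_{j'}=0$ whenever $N_j\ge4$, and the vanishing propagates around each cycle. So the $\zeta_j$ have no poles on $\PP^1_{B_L}$. They lie in $B_L$, and $\kappa\subset L$.
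\end{proof}

\section{Quaternionic bundles and the reduction of $\su$}

Let $C$ be a curve with a rational point $c$ over a field of characteristic zero. Let $M$ be the moduli space of stable rank 2 bundles on $C$ with a fixed determinant $L$ of degree 0. There is no universal bundle $V$, but $\End(V_c)$ and $\mathcal Hom(V_c,V)$ do descend to $M$ and $C\times M$. So an $F$-point of $M$ gives a quaternion algebra $A$ over $F$, a locally free right $A\otimes\cO_C$-module $\cE$ of rank one with reduced norm $\Nrd\cE\cong L$, and a generator of $\cE_c$.

Conversely, such a triple corresponds over $\overline F$ to a rank 2 bundle. If this bundle is stable, the triple has no automorphisms, and it is the one attached to an $F$-point of $M$.

In this section $K$ is the completion of the maximal unramified extension of $\QQ_2(2^{1/255})$. We normalize the valuation by $v(2)=1$, and fractional powers of 2 are powers of $\varpi=2^{1/255}$.

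\subsection{The building blocks}

A \emph{block} is one of the following curves, which have smooth projective models over $\ZZ_2$. Each comes with an odd integer $n$, a section $P$, a formal parameter $z$ at $P$, and the set $G$ of Weierstrass gaps at $P$.
\begin{itemize}
\item $H_n$: the curve $y^2+y=x^n$, with $P=(0,0)$, $z=x$ and $G=\{1,\dots,(n-1)/2\}$.
\item $S$: the curve $y^3=x^5+1$, with $n=15$, $P=\infty$, $x=z^{-3}$ and $G=\{1,2,4,7\}$.
\end{itemize}
The regular differentials have a basis
\[
\omega_j=\sum_{l\ge0}c_{jl}\,z^{j+nl}\,\frac{dz}z\qquad(j\in G).
\]
On $H_n$ we take $x^{j-1}dx/(2y+1)$, so that $c_{jl}=(-1)^l\binom{2l}l$. On $S$ we take, up to a unit, $x^2dx/y^2$, $dx/y$, $x\,dx/y^2$ and $dx/y^2$. Then $c_{2l}=\binom{-1/3}l$, and $c_{jl}=\binom{-2/3}l$ for $j\ne2$.

Put $\rho_j=1-2j/n$. For each $j\in G$ there are a unique $j'\in G$ and a unique power of two $N_j$ satisfying \eqref{type}: the number $n-2j'$ is the odd part of $2n-2j$. This defines a type with index set $G$.

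\begin{lemma}\label{exponents}
Let $i,j\in G$ and $2^hi=j+nl$. Then the integer
\[
e=v(c_{jl})+2^h\rho_i-h-\rho_j=v(c_{jl})+2^h-h-1-2l
\]
is nonnegative. It vanishes exactly when $(i,2^h)$ is $(j,1)$ or $(j',N_j)$.
\end{lemma}

\begin{proof}
The case $h=0$ is clear, so let $h\ge1$. On $H_n$ we have $l\le2^{h-1}-1$, and $v(c_{jl})$ is the sum of the binary digits of $l$. So $2l-v(c_{jl})$ increases strictly with $l$. At $l=2^{h-1}-1$ it equals $2^h-h-1$, and this value of $l$ corresponds to $2^h\rho_i=1+\rho_j$.

On $S$, the number $2^h\rho_i-h-\rho_j$ is positive except for
\[
(i,h)=(1,1),\ (2,1),\ (4,2),\ (4,3),\ (7,4),
\]
where it equals $0,0,-1,0,-3$. The corresponding values of $v(c_{jl})$ are $0,0,1,1,3$.
\end{proof}

We use two stable curves $\cC_0$ over $O$.

(a) For $g\ge16$, attach four copies of $S$ and $g-16$ copies of $H_3$ at their points $P$ to disjoint sections of $\PP^1_O$. The union of their types is admissible: take for $I$ the four indices $j=7$, for which $j'=j$ and $N_j=16$.

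(b) Take $\cC_0=H_{255}$. Label the indices by $255\rho_j$. Then $(1)$, $(17)$, $(9,33)$ and $(5,65)$ are cycles. On their union $\rho_i<1/3$, and $\sum w_i=3+(123-5)/255$. So this type is admissible too.

\subsection{A point with prescribed residue field}

\begin{theorem}\label{rigid}
Let $\cC$ be a stable curve over $O$ with smooth generic fiber $C$, isomorphic modulo $8$ to one of the curves $\cC_0$. Then $\su$ is rigid over $\overline K$.
\end{theorem}

\begin{proof}
Let $\kappa$, $B$, $\tau$, $\zeta_j$ be attached to the type of $\cC_0$. Let $F\supset K$ be complete, with uniformizer $\varpi$ and residue field $\kappa$. We first construct modules on the blocks (Step 1) and deform them to an $F$-point of the moduli space (Step 2). We then show that the field of definition of this point has residue field $\kappa$ (Step 3).

\medskip
\textbf{Step 1.} Lift $x_0^2$ and $y_0^2$ to $a,b\in O_F$. Let $A$ be the quaternion algebra $(a,b)$, and let $\cA$ be the order spanned by its standard basis. The ring $\cA/2$ is commutative, and $\cA/\varpi=B$ is a field. So $A$ is a division algebra with valuation ring $\cA$. The form $\frac12\Trd:\cA\to O_F$ reduces to $\tau$.

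For each block, consider the following equations in unknowns $Z_i\in\cA$, where $X_i=2^{\rho_i}Z_i$:
\begin{equation}\label{log}
\sum_{2^hi=j+nl}c_{jl}\,2^{-h}\Trd\bigl(X_i^{2^h}\bigr)=0\qquad(j\in G).
\end{equation}
Divide the $j$-th equation by $2^{1+\rho_j}$. By Lemma \ref{exponents} the coefficients become integral, and they tend to zero. The reduced equations are \eqref{system}. Lift the $\zeta_i$ arbitrarily and add unknown scalars to them. The Jacobian with respect to these scalars reduces to the identity. So Hensel's lemma gives a solution with $Z_i$ reducing to $\zeta_i$.

Let $\mathrm{AH}(t)=\exp\sum_h t^{2^h}/2^h\in\ZZ_2[[t]]$ be the Artin--Hasse series. Gluing trivial line bundles at $P$ by $\prod_{i\in G}\mathrm{AH}(x_iz^{-i})$, with $x_i$ nilpotent, gives coordinates $x_i$ on the formal Jacobian of the block. Indeed the $z^{-i}$ form a basis of $H^1(\cO)$. The logarithm of this formal group sends a gluing function $f$ to $(\operatorname{Res}\,\omega_j\log f)_j$.

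Modulo 8, glue trivial $\cA$-modules at $P$ by $f=\prod_i\mathrm{AH}(X_iz^{-i})$, with the factors in any order. If $x_i',x_i''$ are the eigenvalues of $X_i$, then
\[
\Nrd f=\prod_i\mathrm{AH}(x_i'z^{-i})\,\mathrm{AH}(x_i''z^{-i}).
\]
This product defines an $O_F$-point of the formal Jacobian, whose logarithm is the left hand side of \eqref{log}. It is thus a torsion point. Since $K$ is algebraically closed in $F$, it is defined over $O$.

\medskip
\textbf{Step 2.} In case (a), glue these modules to the trivial module on $\PP^1$. In both cases we obtain a locally free $\cA\otimes\cO$-module of rank one on $\cC$ modulo 8. Its reduced norm is defined over $O/8$, so it lifts to a line bundle $L$ of degree 0 on $\cC$.

The stack of locally free $\cA\otimes\cO_\cC$-modules of rank one is smooth over $O_F$. Its geometric generic fiber is the stack of rank 2 bundles, in which stable bundles are dense. After a finite unramified extension of $F$, our module modulo 8 lifts to a smooth chart. Its lifts to $O_F$ form a polydisc, which is Zariski dense in a component of the generic fiber of the chart. So there is a lift $\cE$ whose generic fiber is stable. The extension of $F$ replaces $\kappa$ by a finite separable extension. This preserves (N), since $L$ is algebraically closed in $L(u)$ for every field $L$.

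The line bundle $L\otimes(\Nrd\cE)^{-1}$ is trivial modulo 8. So it is the square of a line bundle which is trivial modulo 4. Twisting by the latter, we get $\Nrd\cE\cong L$ without changing $\cE/2$. Let $m\in M(F)$ be the resulting point.

\medskip
\textbf{Step 3.} Let $F_0\subset F$ be the closure of $K(m)$, and let $\kappa_0$ be its residue field. The pair $(A,\cE_F)$ descends to a pair $(A_0,\cE_{F_0})$ over $F_0$. Put $\cA_0=A_0\cap\cA$ and $B_0=\cA_0/\varpi$. The latter is a subfield of $\cA/\varpi$, of degree 4 over $\kappa_0$. The reduced trace shows that $\tau(B_0)\subset\kappa_0$. Since $\tau(1)=1$, the pairing $\tau(ff')$ is nondegenerate on $B_0$. So a basis of $B_0$ stays independent in $\cA/\varpi$, and $\cA=\cA_0\otimes O_F$.

At the generic point of a component of the special fiber, $\cA\otimes\cO$ is a noncommutative valuation ring with uniformizer $\varpi$, because its reduction is a field. The same holds for $\cA_0$. Any two lattices in a module of rank one therefore differ by a power of $\varpi$. So the stalks of $\cE$ at these points descend to $F_0$. Together with $\cE_{F_0}$, they define a reflexive module $\cE_0$ on the normal surface $\cC_{O_{F_0}}$. Its base change to $O_F$ is reflexive and agrees with $\cE$ in codimension one, so it equals $\cE$.

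By faithful flatness, $\cE_0/2$ is a line bundle on $\cC\otimes(\cA_0/2)$. Restrict it to a block. Over $\cA/2$ it becomes the point of the formal Jacobian with coordinates $X_i$ modulo 2. Hence $X_i\in\cA_0+2\cA$. As $\rho_i<1$, this gives $\zeta_i\in B_0$ for all $i$. Then $1,\zeta_1,\zeta_2,\zeta_1\zeta_2$ is a basis of $B_0$, and all the generators $t_1,t_2,s,a_j,b_j,c_j,d_j$ lie in $\kappa_0$.

So $\kappa_0$ is finite separable over the field of Theorem \ref{core}, and it satisfies (N). Proposition \ref{criterion} applies to $m\in M(F_0)$. Finally $M_{\overline K}$ is isomorphic to the stable locus of $\su$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an \'etale chart of the smooth stack $\overline{\cM}_g$ over $\ZZ$ at the curve (a), with \'etale coordinates. The $O$-points congruent to this curve modulo 8 form a polydisc. It contains points with coordinates algebraically independent over $\QQ$. It also contains points with algebraic coordinates and smooth generic fiber. Theorem \ref{rigid} applies to these curves and to $H_{255}$.

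A chain contradicting rigidity over $\CC$ is defined over a finitely generated extension of a field of definition of the curve. Such an extension embeds in $\overline K$, which has infinite transcendence degree. So $\su$ is rigid for all complex curves obtained from the above ones by embedding their fields of definition in $\CC$. These include every very general curve. We conclude by Lemma \ref{dim}.
\end{proof}

\section{Degenerations and variation of the stable birational type}

On a curve with a non-separating node, the gluing at that node contributes three rational parameters. We show that this is incompatible with rigidity.

\begin{proposition}\label{nodes}
Let $C$ be a complex curve of genus $g\ge6$ such that $\su$ is rigid. Let $\cC$ be a stable curve of genus $g$ over $\CC[[t]]$ with smooth generic fiber $C'$. If $\mathcal{SU}_{C'}(2)$ and $\su$ are stably birational over an algebraic closure of $K=\CC((t))$, then the special fiber of $\cC$ is of compact type.
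\end{proposition}

\begin{proof}
Let $\overline M=\su$, and let $M'$ be the stable locus of $\mathcal{SU}_{C'}(2)$. We replace $t$ by a root whenever this is needed.

\medskip
\textbf{Step 1: reduction to the special fiber.} Let $M'\times\Aff^a$ be birational to $\overline M_K\times\Aff^a$, and put $F=\CC(\overline M)(z_1,\dots,z_a)$. The induced rational map $M'\times\Aff^a\dashrightarrow\overline M_K$ sends an $F((t))$-point $(m,z)$ to $\delta$. Restrict it to $M'\times\{z_0\}$ for a general $z_0\in\Aff^a(K)$. This gives a $K$-morphism $\psi:U\to\overline M_K$ on an open set $U\subset M'$ containing $m$.

For $m'\in U(F((t)))$, let $[m']$ be the $R$-equivalence class in $\overline M(F)$ of the limit of $\psi(m')$ at $t=0$. By Lemma \ref{spec}, applied to the line through $z$ and $z_0$, the class $[m]$ is that of $\delta$. By rigidity it contains only generic points.

Let $(A,\cE)$ correspond to $m$. After taking a square root of $t$, the algebra $A$ is defined over $F$. Suppose that it is split. Then $m$ is the class of an extension of $\cO(D)$ by $\cO(-D)$, for a $K$-divisor $D$ of large degree. A line in the space of extensions joins $m$ to a $K$-point of $U$. So $[m]$ contains a complex point, which is impossible. Hence $A$ is a division algebra.

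Replace $\cC$ by a regular semistable model whose special fiber $\Gamma$ has smooth components. Extend $\cE$ to a reflexive $A\otimes\cO$-module on $\cC_{F[[t]]}$. It is locally free of rank one. Its reduced norm is given by a vertical divisor, so it comes from a line bundle $L$ on $\cC$. Let $\overline\cE$ be its restriction to $\Gamma_F$.

\medskip
\textbf{Step 2: moving on the special fiber.} Consider a family of such modules on $\Gamma$, with reduced norm $L$, parametrized by an open set $\operatorname{Spec}R\subset\Aff^1_F$ containing $u=0$ and $u=1$. Suppose that the members at $0$ and $1$ are lifted to $F[[t]]$, with reduced norm $L$ and with generic fibers $m_0,m_1\in U$. We claim that $[m_0]=[m_1]$.

Deformations with fixed reduced norm are unobstructed, and $\operatorname{Spec}R$ is affine. So the family lifts order by order, compatibly with the two given lifts, and it algebraizes over $R[[t]]$. We obtain a rational map from the regular surface $\operatorname{Spec}R[[t]]$ to $\overline M$. Resolve it by blowing up points. The strict transforms of $u=0$ and $u=1$ are joined to that of $t=0$ by chains of exceptional curves. The curves of these chains arise by blowing up nodes, so they are copies of $\PP^1_F$ meeting at $F$-points. This proves the claim.

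\medskip
\textbf{Step 3: cutting a node.} Suppose that $\Gamma$ has a non-separating node. Let $\widetilde\Gamma$ be the normalization at that node, with preimages $p,q$. It is connected, of arithmetic genus $g-1$. Let $\widetilde\cE$ be the pull-back of $\overline\cE$. We claim that $(A,\widetilde\cE)$ descends to a pair $(A_1,\widetilde\cE_1)$ over a subfield $F_1\subset F$ of transcendence degree at most $3g-6$ over $\CC$.

An endomorphism of $\widetilde\cE$ has constant reduced norm, and $A$ stays a division algebra over the function field of each component. So $\End_A(\widetilde\cE)$ embeds in $\End_A(\widetilde\cE_p)\cong A$. If it equals $F$, the pair descends, as in Section 4, to a residue field of the algebraic space of simple rank 2 bundles with fixed determinant on $\widetilde\Gamma$. That space is smooth of dimension $3g-6$. Otherwise it contains a quadratic field $F'=F(\sqrt\alpha)$. Then $A=(\alpha,\beta)$ and $\widetilde\cE=N\otimes_{F'}A$ for a line bundle $N$ on $\widetilde\Gamma_{F'}$. These data depend on at most $2+2(g-1)\le3g-6$ parameters.

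The gluings of $\widetilde\cE_1$ at $p,q$ which have reduced norm $L$ form an affine quadric
\[
Q=\{w\in A_1:\Nrd w=c\},\qquad c\in F_1^* ,
\]
and $\overline\cE$ is an $F$-point of $Q$.

\medskip
\textbf{Step 4: the quadric has an $F_1$-point.} Fix an isomorphism $\Nrd\widetilde\cE_1\cong L|_{\widetilde\Gamma}$. For $x\in\widetilde\Gamma(\CC)$, compare the reduced norm of a generator of the fiber at $x$ with a complex basis of $L_x$. This defines a class $\chi(x)\in F_1^*/\Nrd A_1^*$, and $c$ represents $\chi(p)/\chi(q)$. It suffices to show that $\chi$ is constant on each component $\Gamma'$.

Extend $\chi$ to divisors, and let $h\in\CC(\Gamma')^*$. Let $f$ be the reduced norm of a rational section of $\widetilde\cE_1|_{\Gamma'}$, divided by a complex rational section of $L$. Choose both sections to be generators along $\operatorname{div}h$. By Weil reciprocity, $\chi(\operatorname{div}h)$ is the class of
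\[
f(\operatorname{div}h)=h(\operatorname{div}f).
\]
A reduced norm has even order at every closed point whose residue field does not split $A_1$. Squares, complex numbers and norms from splitting fields are all reduced norms. Hence $\chi(\operatorname{div}h)=1$. So $\chi$ induces a homomorphism from the divisible group $\Pic^0(\Gamma')(\CC)$ to a group of exponent 2, and this homomorphism is trivial.

\medskip
Now join $\overline\cE$ to an $F_1$-point of $Q$ by a rational curve in a plane section of $Q$. Lift the corresponding module to $F_1[[t]]$. By smoothness, as in the proof of Theorem \ref{rigid}, we can arrange that its generic fiber $m_1$ lies in $U$. No field extension is needed if we use as a chart the Quot scheme of $A_1$-linear quotients of $(A_1\otimes\cO(-l))^{\oplus N}$ with $l,N$ large. By Step 2 we have $[m]=[m_1]$. This class then contains a point of $\overline M(F_1)$, which is not generic. This contradicts Step 1.
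\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
We showed in Section 4 that $\su$ is rigid. Every point of the closure of $T$ is a limit along a curve in $T$. The geometric generic fiber over that curve is isomorphic to a very general closed fiber, by a field isomorphism fixing a countable field of definition of $C$ and of the family. So Proposition \ref{nodes} applies, and (i) follows.

By (i), the closure of the Torelli image of $T$ is a compact subvariety of the moduli space of principally polarized abelian varieties. It contains the Jacobian of $C$, which is Hodge generic. By \cite{GMST}, a compact subvariety through a Hodge generic point has dimension at most $g-1$. This gives (ii).
\end{proof}

\end{document}
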